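\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\ess}{\Sigma_{\rm ess}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\Gr}{Gr}

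\title[On intersection cohomology and flag vectors]{On intersection cohomology and\\ the flag vector of a toric variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The intersection cohomology Betti numbers of a complete toric variety see only a small part of the flag vector of its fan. Fine asked for an extension of intersection cohomology whose Betti numbers record all of it. We construct such an extension and recover the flag vector by an explicit linear formula. In particular, homeomorphic complete toric varieties have the same flag vector. For a complete variety with locally conical singularities, the new groups are pure and compute the virtual Poincar\'e polynomial, which is therefore a topological invariant in this class.
\end{abstract}
\thanks{\emph{2020 Mathematics Subject Classification} 32S60, 14M25, 52B05, 32S35.}

\maketitle
\setcounter{tocdepth}{1}
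\tableofcontents

\section*{Introduction}

This article deals with the combinatorial information that can be read from the topological space underlying a complex toric variety.

Let $\Sigma$ be a complete rational fan of dimension $n$ and let $X(\Sigma)$ be its toric variety. For a subset $J=\{j_1<\dots<j_m\}$ of $\{1,\dots,n\}$, the \emph{flag number} $f_J(\Sigma)$ counts the chains of cones $\tau_1<\dots<\tau_m$ with $\dim\tau_l=j_l$. These numbers form the \emph{flag vector} of $\Sigma$, which is equivalent to its $cd$-index \cite{BK91}. By a theorem of Bayer and Billera \cite{BB85}, the flag vectors span a space whose dimension is the Fibonacci number $F_{n+1}$.

If $\Sigma$ is simplicial, then the flag vector and the Betti numbers of $X(\Sigma)$ determine each other. In general, the Betti numbers are not combinatorial invariants of $\Sigma$ \cite{McC89}. The intersection cohomology Betti numbers are linear functions of the flag vector (see \cite{Sta87,DL91,Fie91}), but only $\lfloor n/2\rfloor+1$ of them are independent. Kalai \cite{Kal88} and Lee \cite{Lee11} completed them to systems of invariants equivalent to the flag vector. Their constructions use the cones of $\Sigma$, that is, the torus orbits, and a homeomorphism need not respect the orbits. In fact the face poset is not a topological invariant: three successive blow-ups of $\PP^3$ at fixed points give diffeomorphic varieties with different face posets (see \cite{CPS10}).

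In \cite{Fin97}, Fine raised the problem of extending intersection homology by groups which are defined topologically, vanish on nonsingular varieties, and record the whole flag vector. He proposed \emph{local-global} groups (see also \cite{Fin98}) and gave a heuristic formula for their expected Betti numbers. To our knowledge, no topologically defined groups have been proved to record the flag vector. Our first result provides such groups. They are indexed by sequences of integers $a$ called \emph{words} (see \ref{words}), and only finitely many words occur in each dimension.

\begin{theorem}\label{main1}
To every complex variety $X$ and every word $a$ one can attach a finite dimensional graded $\QQ$-vector space $IH^{\star}_a(X)$, with Betti numbers $b^k_a(X)$, such that the following hold.
\begin{itemize}
\item[(i)] The numbers $b^k_a(X)$ depend only on the homeomorphism type of $X$.
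\item[(ii)] If $X$ has pure dimension $n$, then $IH^\star_{(n)}(X)=IH^\star(X;\QQ)$. If moreover $X$ is a rational homology manifold, then all the other groups vanish.
\item[(iii)] For a complete fan $\Sigma$, the numbers $b^k_a(X(\Sigma))$ depend only on the face poset of $\Sigma$, and they vanish for odd $k$.
\item[(iv)] For every $n$ and every $J\subseteq\{1,\dots,n\}$ there are integers $c_{J,a,k}$ such that
$$f_J(\Sigma)=\sum_{a,k}c_{J,a,k}\,b^k_a(X(\Sigma))$$
for all complete fans $\Sigma$ of dimension $n$.
\end{itemize}
In particular, homeomorphic complete toric varieties have the same flag vector.
\end{theorem}

The integers $c_{J,a,k}$ come from a closed formula (see Proposition \ref{formula}). The same formula shows that the topological type of a toric singularity at a fixed point determines the flag vector of its cone (see Theorem \ref{main}).

Let us say which part of Fine's programme this does not achieve. He also wanted each new Betti number to be a linear function of the flag vector, and he wanted an analogue of the ring structure. Our numbers determine the flag vector linearly, but they are not linear functions of it (see Remark \ref{nonlinear}). We construct no product, and we do not identify our groups with his. Fine later showed that a natural class of linear extensions of the $h$-vector takes negative values on some polytopes \cite{Fin09}.

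The new groups are also useful beyond the toric case. We say that a variety is \emph{locally conical} if each of its points has a common \'etale neighborhood with the vertex of a weighted cone (see \ref{conical}). Examples are toroidal varieties, Schubert varieties, good quotients of smooth varieties by reductive groups, and varieties with isolated weighted homogeneous singularities. Let $p(X;t)$ be the virtual Poincar\'e polynomial of $X$, and put $P_a(X;t)=\sum_k b^k_a(X)t^k$. Every word $a$ has an order $o(a)$, a weight $|a|$ and a dimension $e(a)$.

\begin{theorem}\label{main2}
Let $X$ be a complete locally conical variety. Then $IH^k_a(X)$ carries a pure Hodge structure of weight $k+|a|$ and is dual to $IH^{2e(a)-k}_a(X)$. If $X$ is projective, then $IH^\star_a(X)$ satisfies the hard Lefschetz theorem with middle degree $e(a)$. Moreover,
$$p(X;t)=\sum_a(-1)^{o(a)}\,t^{|a|}\,P_a(X;t).$$
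In particular, homeomorphic complete locally conical varieties have the same virtual Poincar\'e polynomial.
\end{theorem}

The weight filtration of a complete variety is not a topological invariant in general, as Steenbrink and Stevens showed \cite{SS84}. It has a topological description for normal crossing varieties \cite{McC83}, and so does its top graded piece for all complete varieties \cite{Web04}. Relations between weights and intersection cohomology Betti numbers appear in \cite{Dur95} for isolated singularities and in \cite{CMS08} for a given Whitney stratification with trivial monodromy.

To define our groups, we restrict a cohomology sheaf of an intersection complex to a smaller stratum, take the intersection complex with these coefficients, and iterate. The strata are built along the way, as for the canonical filtration of Goresky and MacPherson \cite[Section 4]{GM83}. The idea of organizing local intersection cohomology classes in global families is Fine's, and in the toric case the resulting numbers are variants of Kalai's convolutions \cite{Kal88}.

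The article has three sections. Section 1 collects facts on fans and on intersection cohomology. In Section 2 we construct the groups and prove Theorem \ref{main2}. Section 3 treats toric varieties and completes the proof of Theorem \ref{main1}.

\begin{notation}
A \emph{variety} is a reduced separated scheme of finite type over $\CC$, possibly reducible. Homeomorphisms and sheaves refer to the Euclidean topology, and sheaves have rational coefficients. We write $\HH^iK$ for the cohomology sheaves of a complex $K$. Cones are rational, polyhedral and strongly convex, and $\sigma\leq\tau$ means that $\sigma$ is a face of $\tau$.
\end{notation}

\section{Preliminaries}

\subsection{Preliminaries on fans}
Let $N$ be a lattice of rank $n$ and let $\Sigma$ be a fan in $N_\QQ$. For $\sigma\in\Sigma$ we denote by $U_\sigma$, $O(\sigma)$ and $V(\sigma)$ the corresponding affine chart, orbit and orbit closure in $X(\Sigma)$. The variety $V(\sigma)$ is toric of dimension $\codim\sigma=n-\dim\sigma$. Its fan $\Sigma/\sigma$ consists of the images $\tau/\sigma$ of the cones $\tau\geq\sigma$ modulo the span of $\sigma$.

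\subsection{}
The \emph{$g$-polynomial} $g(\rho;q)=\sum_i g_i(\rho)q^i$ of a cone $\rho$ is defined as follows \cite{Sta87}. It is $1$ for the zero cone. Otherwise it is the unique polynomial of degree less than $\dim\rho/2$ such that
\begin{equation}\label{rec}
q^{\dim\rho}\,g(\rho;q^{-1})=\sum_{\tau\leq\rho}g(\tau;q)\,(q-1)^{\dim\rho-\dim\tau}.
\end{equation}
It depends only on the face poset, it is multiplicative on direct sums, and it equals $1$ on simplicial cones. The coefficient $g_1(\rho)$ is the number of rays minus $\dim\rho$, that is, the dimension of the space of linear relations among the ray generators. For any fan $\Sigma$ and any $\sigma\in\Sigma$ we put
\begin{equation}\label{hpol}
h(\Sigma/\sigma;q)=\sum_k h_k(\Sigma/\sigma)\,q^k=\sum_{\tau\geq\sigma}g(\tau/\sigma;q)\,(q-1)^{n-\dim\tau}.
\end{equation}
We let $g_i=h_i=0$ when $i$ is not an integer.

\subsection{}
A ray of a cone $\tau$ is an \emph{apex} if it is not in the linear span of the other rays. This means that the other rays lie in a common facet, so it is a property of the face poset. A cone is \emph{essential} if it has no apex. For instance, the zero cone is essential. We denote by $\ess$ the poset of essential cones of $\Sigma$.

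The \emph{core} $c(\tau)$ is the cone generated by the rays of $\tau$ which are not apexes. No linear relation among the rays involves an apex. Hence $c(\tau)$ is an essential face of $\tau$, and $\tau=c(\tau)\oplus\delta$ for a simplicial cone $\delta$.

\begin{lemma}\label{core}
Let $\sigma$ be an essential face of a cone $\tau$. Then $\sigma\leq c(\tau)$ and $g(\tau/\sigma;q)=g(c(\tau)/\sigma;q)$. If $\sigma\neq c(\tau)$, then $g_1(\sigma)<g_1(\tau)$.
\end{lemma}

\begin{proof}
Every ray of $\sigma$ occurs in a linear relation, so it is not an apex of $\tau$. Thus $\sigma\leq c(\tau)$ and $\tau/\sigma\simeq(c(\tau)/\sigma)\oplus\delta$, which gives the equality. A ray of $c(\tau)$ outside $\sigma$ occurs in a relation among the rays of $\tau$, and this relation is not supported on $\sigma$. This gives the inequality.
\end{proof}

\subsection{Preliminaries on intersection cohomology}\label{ic}
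Let $Z$ be a variety of pure dimension $e$ and let $L$ be a local system on a dense Zariski open subset. We normalize the intersection complex $IC(Z,L)$ so that it is generically $L$ in degree $0$. Thus $IC(Z,L)[e]$ is perverse. We write $IC_Z$ when $L=\QQ$, and we extend complexes on closed subsets by zero.

The complex $IC(Z,L)$ is a local topological invariant of the pair $(Z,L)$. More precisely, a homeomorphism between open subsets of $Z$ and $Z'$ which identifies the local systems $L$ and $L'$, together with their domains, identifies the intersection complexes (see \cite[Section 4]{GM83} and \cite[V.4]{Bor84}). In the toric case we have the following result \cite{Sta87,DL91,Fie91}.

\begin{theorem}\label{toricih}
For $\sigma\leq\tau$ in $\Sigma$, the stalk of $\HH^iIC_{V(\sigma)}$ at a point of $O(\tau)$ has dimension $g_{i/2}(\tau/\sigma)$. If $\Sigma$ is complete, then $IH^k(V(\sigma);\QQ)$ has dimension $h_{k/2}(\Sigma/\sigma)$.
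\end{theorem}

\subsection{}
A variety $S$ is a \emph{rational homology manifold of dimension $e$} if its rational local homology at every point is that of $\RR^{2e}$. In this case the fundamental class identifies the dualizing complex with $\QQ_S[2e]$.

\begin{lemma}\label{rhm}
Let $S$ be a rational homology manifold of dimension $e$. Then $IC(S,L)=L$ for every local system $L$ on $S$. If $K$ is a bounded complex on $S$ whose cohomology sheaves are local systems, then ${}^pH^{i+e}(K)=(\HH^iK)[e]$.
\end{lemma}

\begin{proof}
The complex $L[e]$ and its Verdier dual $L^\vee[e]$ are concentrated in degree $-e$. So $L[e]$ satisfies the support and cosupport conditions of an intersection complex. In particular $(\HH^iK)[e]$ is perverse for every $i$, and the second claim follows by induction on the truncation triangles of $K$.
\end{proof}

\subsection{}\label{mhm}
We will use the following properties of algebraic mixed Hodge modules \cite{Sai88,Sai90}.
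\begin{itemize}
\item[(a)] The functors $f_\star,f_!,f^\star,f^!$ and the intermediate extension lift to mixed Hodge modules, compatibly with \'etale base change. The functor to perverse sheaves is exact and faithful.
\item[(b)] The functor $f_\star$ does not decrease weights, the functors $f^\star$ and $f_!$ do not increase them, and the intermediate extension preserves purity.
\item[(c)] On a smooth variety of dimension $e$, a mixed Hodge module with underlying complex $L[e]$, where $L$ is a local system, is a variation of mixed Hodge structure. It is pure of weight $w+e$ exactly when its fibers are pure of weight $w$.
\item[(d)] The perverse sheaf underlying a pure Hodge module is self-dual. On a projective variety, its hypercohomology satisfies the hard Lefschetz theorem.
\end{itemize}
For $\MM\in D^b\MHM(Z)$ we put
$$p(Z,\MM)=\sum_{k,w}(-1)^{k+w}\dim\Gr^W_wH^k_c(Z,\MM)\;t^w.$$
This is additive for distinguished triangles and for partitions of $Z$ into locally closed subvarieties. For the constant object $\QQ^H_Z$ it is the \emph{virtual Poincar\'e polynomial} $p(Z;t)$.

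\subsection{}\label{conical}
A \emph{weighted cone} is a nonempty closed subvariety $C\subseteq\CC^s$ which is stable under a diagonal $\Gm$-action with positive weights $w_1,\dots,w_s$. Its \emph{vertex} is the origin. A variety $X$ is \emph{locally conical} if for every $x\in X$ there are a weighted cone $C$ and \'etale maps of pointed varieties
$$(X,x)\longleftarrow(Y,y)\longrightarrow(C,0).$$
Such a cone $C$ is again locally conical. Indeed, every point in the image of $Y$ shares an \'etale neighborhood with a point of $X$, and $\Gm$ moves any point of $C$ into this image.

The next lemma is the classical purity argument for contracting actions (compare \cite{Spr84,DL91}).

\begin{lemma}\label{contract}
Let $C$ be a weighted cone and let $\MM\in D^b\MHM(C)$ be pure of weight $w$. Assume that the cohomology sheaves of the underlying complex are locally constant on the $\Gm$-orbits. Then the $i$-th cohomology of the stalk of $\MM$ at the vertex is pure of weight $w+i$.
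\end{lemma}

\begin{proof}
The homeomorphism $z_j\mapsto z_j|z_j|^{1/w_j-1}$ of $\CC^s$ turns the action of $\RR_{>0}$ into the usual scaling. By \cite[Proposition 3.7.5]{KS90}, the restriction from $H^i(C,\MM)$ to the $i$-th cohomology of the stalk is therefore bijective. It is a morphism of mixed Hodge structures. By \ref{mhm} (b), its source has weights $\geq w+i$ and its target has weights $\leq w+i$.
\end{proof}

\section{Betti numbers of locally conical varieties}

In this section we define the groups $IH^\star_a(X)$ for an arbitrary variety $X$. We then determine their weights when $X$ is locally conical.

\subsection{}\label{words}
A \emph{word} is a sequence of integers
$$a=(e_0;\,i_1,e_1;\,\dots;\,i_m,e_m)$$
with $m\geq0$, $e_0>\dots>e_m\geq0$ and $0\leq i_j<e_{j-1}-e_j$. Its \emph{order}, \emph{weight} and \emph{dimension} are
$$o(a)=m,\qquad |a|=i_1+\dots+i_m,\qquad e(a)=e_m.$$
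A word of positive order can be written uniquely as $(a;i,e)$, where $a$ is a word.

\subsection{}\label{construction}
By descending induction on $e$, we construct a closed subvariety $X_e\subseteq X$ of dimension at most $e$, a Zariski open subset $S_e\subseteq X_e$, and a constructible complex $K_a$ for every word $a$ with $e(a)=e$. We start with $X_e=X$ for $e=\dim X$, and we let $K_a=0$ when $e_0>\dim X$.

Assume that $X_e$ and the complexes $K_a$ with $e(a)>e$ are defined. Let $S_e$ be the largest Euclidean open subset of $X_e$ such that
\begin{itemize}
\item[(1)] $S_e$ is a rational homology manifold of dimension $e$;
\item[(2)] the sheaves $\HH^iK_a$ with $e(a)>e$ are locally constant on $S_e$.
\end{itemize}
Only finitely many nonzero sheaves occur in (2). Choose an algebraic Whitney stratification of $X_e$ with connected strata on which they are locally constant. By local topological triviality, $S_e$ is a union of strata, and it contains those of dimension $e$. Hence $S_e$ is Zariski open in $X_e$, and $X_{e-1}=X_e\setminus S_e$ has dimension at most $e-1$. We define local systems on $S_e$ by
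$$L_{(e)}=\QQ_{S_e},\qquad L_{(a;i,e)}=(\HH^iK_a)|_{S_e}.$$
Finally, for every word $b$ with $e(b)=e$ we put $K_b=IC(\overline{S_e},L_b)$.

The sets $S_e$ form a partition of $X$, and all the sheaves $\HH^iK_a$ are locally constant on each of them. For $e<e(a)$, the support condition shows that $(\HH^iK_a)|_{S_e}$ vanishes unless $0\leq i<e(a)-e$. This explains the bounds in \ref{words}.

\begin{definition}
We put $IH^k_a(X)=H^k(X,K_a)$ and $b^k_a(X)=\dim IH^k_a(X)$.
\end{definition}

If $X$ has pure dimension $n$, then $S_n$ is dense and $K_{(n)}=IC_X$. If $X$ is a rational homology manifold, then $S_n=X$. This proves Theorem \ref{main1} (ii). Assertion (i) is a special case of the following statement.

\begin{proposition}\label{invariance}
Let $\varphi:U\to U'$ be a homeomorphism between open subsets of two varieties $X$ and $X'$. Then $\varphi(U\cap S_e)=U'\cap S'_e$ for all $e$, and $\varphi^\star(K'_a|_{U'})\simeq K_a|_U$ for all words $a$.
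\end{proposition}

\begin{proof}
Starting the construction at a larger value of $e$ only adds empty sets $S_e$, so we may start both constructions at the same value. Assume that $\varphi$ matches $X_e$ with $X'_e$, and $K_a$ with $K'_a$ whenever $e(a)>e$. Conditions (1) and (2) are local and topological. So $\varphi$ matches $S_e$ with $S'_e$, their closures, and $X_{e-1}$ with $X'_{e-1}$. It also matches $L_b$ with $L'_b$ when $e(b)=e$, and then $K_b$ with $K'_b$ by \ref{ic}.
\end{proof}

\subsection{}
The construction lifts to mixed Hodge modules. Let $\iota_e:S_e\to X$ be the inclusion. By induction on the order we put
$$\LL_{(e)}=\QQ^H_{S_e}[e],\qquad \KK_a=(\iota_{e(a)})_{!\star}\,\LL_a[-e(a)],\qquad \LL_{(a;i,e)}=H^{i+e}(\iota_e^\star\KK_a).$$
By Lemma \ref{rhm}, the object $\LL_a$ is a mixed Hodge module with underlying perverse sheaf $L_a[e(a)]$, and $\KK_a$ lifts $K_a$. These objects commute with \'etale pullback, by Proposition \ref{invariance} and \ref{mhm} (a).

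\begin{proposition}\label{purity}
If $X$ is locally conical, then $\KK_a$ is pure of weight $|a|$ for every word $a$.
\end{proposition}

\begin{proof}
We argue by induction on the order, for all locally conical varieties at once. By Lemma \ref{rhm}, the module $\LL_a$ is the intermediate extension of its restriction to the smooth locus of $S_{e(a)}$. In view of \ref{mhm} (b) and (c), it suffices to show that its fibers on this locus are pure of weight $|a|$. This is clear in order $0$.

Assume the result for $a$ and consider a word $(a;i,e)$. Let $x$ be a smooth point of $S_e$. Every cohomology object of $\iota_e^\star\KK_a$ has its stalk at $x$ concentrated in degree $-e$. Hence the fiber of $\LL_{(a;i,e)}$ at $x$ is the $i$-th cohomology of the stalk of $\KK_a$ at $x$, as a mixed Hodge structure.

Choose a weighted cone $C$ for the point $x$ as in \ref{conical}, and let $\KK^C_a$ be the complex constructed on $C$. By \'etale pullback, the stalk of $\KK_a$ at $x$ is isomorphic to the stalk of $\KK^C_a$ at the vertex. Since $C$ is locally conical, $\KK^C_a$ is pure of weight $|a|$ by induction. By Proposition \ref{invariance}, each part of the partition of $C$ is $\Gm$-stable. So the cohomology sheaves of the underlying complex are locally constant on the orbits. Lemma \ref{contract} shows that the fiber is pure of weight $|a|+i$.
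\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $X$ is complete, purity, duality and the hard Lefschetz theorem follow from Proposition \ref{purity} and \ref{mhm} (b), (d). Purity gives
$$p(X,\KK_a)=(-t)^{|a|}P_a(X;t).$$
Put $p_a=(-1)^{|a|}\,p(S_{e(a)},\LL_a[-e(a)])$. The complex $\KK_a$ vanishes on $S_e$ for $e>e(a)$, and it restricts to $\LL_a[-e(a)]$ on $S_{e(a)}$. For $e<e(a)$, the class of its restriction to $S_e$ in the Grothendieck group is the sum over $i$ of $(-1)^i$ times the class of $\LL_{(a;i,e)}[-e]$. By additivity,
$$t^{|a|}P_a(X;t)=p_a+\sum_{i,e}p_{(a;i,e)}.$$
We multiply by $(-1)^{o(a)}$ and sum over all words. Each $p_b$ with $o(b)>0$ occurs twice with opposite signs. There remains
$$\sum_e p_{(e)}=\sum_e p(S_e;t)=p(X;t).$$
The last assertion now follows from Proposition \ref{invariance}.
\end{proof}

\begin{remark}
The formula needs a hypothesis on the singularities. Let $X$ be a complete normal surface whose only singular point is a cusp. The stalk of $\HH^1IC_X$ at this point has dimension $1$ and weight $0$, so that $p(X;t)=P_{(2)}(X;t)+1$. The sum in Theorem \ref{main2} equals $P_{(2)}(X;t)-t$.
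\end{remark}

\section{Flag vectors in the toric case}

\subsection{A description of the strata}
Let $\Sigma$ be any fan in $N_\QQ$ and let $X=X(\Sigma)$. We first identify the objects of \ref{construction}. For $\sigma\in\ess$ we put
$$S(\sigma)=\bigcup_{c(\tau)=\sigma}O(\tau).$$
The cones $\tau/\sigma$ with $c(\tau)=\sigma$ form a simplicial subfan of $\Sigma/\sigma$, and $S(\sigma)$ is its toric variety. So $S(\sigma)$ is a rational homology manifold, open and dense in $V(\sigma)$. By Lemma \ref{core}, for $\rho\in\ess$ the variety $V(\rho)$ contains $S(\sigma)$ if $\rho\leq\sigma$ and is disjoint from it otherwise.

\begin{lemma}\label{constant}
Let $\rho\leq\sigma$ be essential cones. Then $\HH^iIC_{V(\rho)}$ is constant of rank $g_{i/2}(\sigma/\rho)$ on $S(\sigma)$.
\end{lemma}

\begin{proof}
Let $\tau$ be a cone with core $\sigma$, and let $v_1,\dots,v_l\in N$ generate its apexes. Let $N_\sigma$ be the intersection of $N$ with the span of $\sigma$. Choose a sublattice of finite index of the form
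$$N'=N_\sigma\oplus\ZZ v_1\oplus\dots\oplus\ZZ v_l\oplus N''\subseteq N.$$
The toric variety of $\tau$ for the lattice $N'$ is $C_\sigma\times W$. Here $C_\sigma$ is the toric variety of $\sigma$ for $N_\sigma$, with fixed point $0$, and $W$ is the product of $\CC^l$ and a torus. The natural map $\pi:C_\sigma\times W\to U_\tau$ is the quotient by a finite subgroup $\Gamma$ of the torus $\TT'$ of $N'$.

The preimage of $V(\rho)$ is $V'\times W$ for an orbit closure $V'\subseteq C_\sigma$, and the preimage of $S(\sigma)$ is $\{0\}\times W$. Since $\pi$ is finite, we have
$$IC_{V(\rho)}|_{U_\tau}\simeq(\pi_\star IC_{V'\times W})^\Gamma.$$
As $W$ is smooth, the sheaf $\HH^iIC_{V'\times W}$ is constant on $\{0\}\times W$. The action of $\Gamma$ on its space of sections over $\{0\}\times W$ is trivial, because it extends to the connected group $\TT'$. Hence $\HH^iIC_{V(\rho)}$ is constant on $S(\sigma)\cap U_\tau$.

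It follows that this sheaf is locally constant on $S(\sigma)$ and constant on a dense Zariski open subset. Since $S(\sigma)$ is normal, it is constant. Its rank is given by Theorem \ref{toricih}.
\end{proof}

For a word $a=(e_0;i_1,e_1;\dots;i_m,e_m)$ and for $\sigma\in\ess$, we put
$$\mu_a(\sigma)=\sum_{\sigma_0<\dots<\sigma_m=\sigma}\ \prod_{j=1}^m g_{i_j/2}(\sigma_j/\sigma_{j-1}),$$
where the sum runs over the chains in $\ess$ with $\codim\sigma_j=e_j$ for all $j$.

\begin{proposition}\label{strata}
The set $S_e$ is the disjoint union of the varieties $S(\sigma)$, where $\sigma$ runs over the essential cones of codimension $e$. For every word $a$ we have
$$K_a\simeq\bigoplus_{\sigma\in\ess}IC_{V(\sigma)}^{\oplus\mu_a(\sigma)}.$$
\end{proposition}

\begin{proof}
We use descending induction on $e$. Assume that $X_e$ is the union of the varieties $V(\rho)$ with $\rho\in\ess$ and $\codim\rho\leq e$, and that the formula for $K_a$ holds when $e(a)>e$. This is true for $e=n$.

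Let $\sigma\in\ess$ have codimension $e$. The set $S(\sigma)$ meets none of the other varieties $V(\rho)$ in this union, so it is open in $X_e$. It satisfies condition (1) of \ref{construction}, and it satisfies (2) by Lemma \ref{constant}. Thus $S(\sigma)\subseteq S_e$.

Conversely, let $x\in S_e\cap O(\tau)$. By (1), the point $x$ lies on an $e$-dimensional component $V(\sigma)$ of $X_e$, where $\sigma\leq\tau$ is essential. The sheaf $\HH^2IC_X$ is locally constant on $S_e$. This follows from (2) if $e<n$, and from Lemma \ref{rhm} if $e=n$. Its rank is $g_1(\tau)$ at $x$ and $g_1(\sigma)$ on $O(\sigma)$, and $x$ is in the closure of $O(\sigma)$. So $g_1(\tau)=g_1(\sigma)$, and Lemma \ref{core} gives $c(\tau)=\sigma$. Hence $x\in S(\sigma)$.

This describes $S_e$. Its complement $X_{e-1}$ in $X_e$ is the union of the orbits $O(\tau)$ with $\codim c(\tau)<e$, which has the required form by Lemma \ref{core}. Finally, by Lemma \ref{constant}, the local system $L_{(a;i,e)}$ is constant on $S(\sigma)$ of rank
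$$\sum_{\rho\in\ess,\ \rho<\sigma}\mu_a(\rho)\,g_{i/2}(\sigma/\rho)=\mu_{(a;i,e)}(\sigma),$$
and $L_{(e)}$ is constant of rank $1=\mu_{(e)}(\sigma)$. Taking intersection complexes completes the induction.
\end{proof}

For a complete fan, Theorem \ref{toricih} now gives
\begin{equation}\label{betti}
b^k_a(X(\Sigma))=\sum_{\sigma\in\ess}\mu_a(\sigma)\,h_{k/2}(\Sigma/\sigma).
\end{equation}
This proves Theorem \ref{main1} (iii).

\begin{remark}\label{nonlinear}
For $n=3$, the number $b^0_{(0)}$ counts the non-simplicial cones. Take the face fan of a pyramid over an $l$-gon. Its flag vector is an affine function of $l$, while $b^0_{(0)}$ is $0$ for $l=3$ and $1$ for all $l\geq4$. So $b^0_{(0)}$ is not a linear function of the flag vector.
\end{remark}

\subsection{Calculation of the flag vector}
The sums \eqref{betti} involve only essential cones, whereas flag numbers count all cones. We pass from the former to the latter through the generating function of \cite{Ehr96}. For $r\geq1$ we put
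$$F^{(r)}_\Sigma=\sum_{\tau_1\leq\dots\leq\tau_r}x_0^{\dim\tau_1}\,x_1^{\dim\tau_2-\dim\tau_1}\cdots x_r^{\,n-\dim\tau_r},$$
where the $\tau_j$ are cones of $\Sigma$. Every flag number of $\Sigma$ is a coefficient of $F^{(n)}_\Sigma$. For a cone $\rho$, we denote by $F^{(r)}_\rho$ the same sum for the fan of faces of $\rho$, with $n$ replaced by $\dim\rho$, and we let $F^{(0)}_\rho=x_0^{\dim\rho}$. We will use the variables
$$s_j=x_0+\dots+x_{j-1},\qquad q_j=s_{j+1}/s_j,$$
so that $x_j=s_j(q_j-1)$ for $j\geq1$.

All matrices and vectors below are indexed by $\ess$. Let $G(q)$ be the matrix whose $(\sigma,\rho)$ entry is $g(\rho/\sigma;q)$ if $\sigma\leq\rho$ and $0$ otherwise. It is unitriangular. Let $D(q)$ be the diagonal matrix with entries $q^{\dim\sigma}$, and put
$$M(q)=G(q)^{-1}\,D(q^{-1})\,G(q^{-1}).$$
Let $\mathbf h(q)$ be the column vector with entries $h(\Sigma/\sigma;q)$, and let $\mathbf 1$ be the row vector whose entries are all $1$.

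\begin{proposition}\label{formula}
For every fan $\Sigma$ and every $r\geq1$ we have
$$F^{(r)}_\Sigma=s_r^{\,n}\;\mathbf 1\,M(q_1)\cdots M(q_{r-1})\,G(q_r)^{-1}\,\mathbf h(q_r).$$
For $\rho\in\ess$, the $\rho$-entry of $\mathbf 1\,M(q_1)\cdots M(q_r)$ is $s_{r+1}^{-\dim\rho}F^{(r)}_\rho$.
\end{proposition}

\begin{proof}
Define a matrix $A(q)$ and a column vector $\mathbf a(q)$ by
$$A_{\sigma\rho}(q)=\sum_{\substack{\tau\leq\rho\\ c(\tau)=\sigma}}(q-1)^{\dim\rho-\dim\tau},\qquad \mathbf a_\sigma(q)=\sum_{\substack{\tau\in\Sigma\\ c(\tau)=\sigma}}(q-1)^{n-\dim\tau}.$$
In \eqref{rec} for the cone $\rho/\sigma$ and in \eqref{hpol}, we group the cones $\tau\geq\sigma$ according to their cores. By Lemma \ref{core} this gives
$$G(q)A(q)=D(q^{-1})\,G(q^{-1})\,D(q),\qquad G(q)\,\mathbf a(q)=\mathbf h(q).$$
Equivalently,
\begin{equation}\label{inv}
A(q)D(q^{-1})=M(q),\qquad \mathbf a(q)=G(q)^{-1}\mathbf h(q).
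\end{equation}

Let $\mathbf u^{(r)}$ be the row vector with entries $s_{r+1}^{-\dim\sigma}F^{(r)}_\sigma$, so that $\mathbf u^{(0)}=\mathbf 1$. The polynomial $F^{(r-1)}_\tau$ is multiplicative on direct sums of cones, and it equals $s_r$ for a ray. Therefore
$$F^{(r-1)}_\tau=s_r^{\dim\tau}\,\mathbf u^{(r-1)}_{c(\tau)}$$
for every $\tau\in\Sigma$. Sorting the chains by their last cone, we obtain
\begin{align*}
F^{(r)}_\Sigma&=\sum_{\tau\in\Sigma}F^{(r-1)}_\tau\,x_r^{\,n-\dim\tau}\\
&=s_r^{\,n}\sum_{\tau\in\Sigma}\mathbf u^{(r-1)}_{c(\tau)}\,(q_r-1)^{n-\dim\tau}=s_r^{\,n}\;\mathbf u^{(r-1)}\,\mathbf a(q_r).
\end{align*}
The same computation for the faces of an essential cone $\rho$ shows that $F^{(r)}_\rho$ is $s_r^{\dim\rho}$ times the $\rho$-entry of $\mathbf u^{(r-1)}A(q_r)$. This means that
$$\mathbf u^{(r)}=\mathbf u^{(r-1)}A(q_r)D(q_r^{-1}).$$
Both assertions follow from \eqref{inv} by induction on $r$.
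\end{proof}

We can now prove Theorem \ref{main1} (iv), together with two refinements.

\begin{theorem}\label{main}
Let $n\geq1$.
\begin{itemize}
\item[(i)] For complete fans $\Sigma$ of dimension $n$, every flag number is a linear combination of the numbers $b^k_a(X(\Sigma))$, with integer coefficients independent of $\Sigma$.
\item[(ii)] A homeomorphism $\varphi:X(\Sigma)\to X(\Sigma')$ of complete toric varieties induces an isomorphism of posets $\sigma\mapsto\sigma'$ from $\ess$ to $\ess'$ such that $\varphi(V(\sigma))=V(\sigma')$. The cones $\sigma$ and $\sigma'$ have the same flag vector, and so do the fans $\Sigma/\sigma$ and $\Sigma'/\sigma'$.
\item[(iii)] Let $\tau$ and $\tau'$ be full dimensional cones. If the germs of $U_\tau$ and $U_{\tau'}$ at their fixed points are homeomorphic, then $\tau$ and $\tau'$ have the same flag vector.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Write $G=I+B$. The matrix $B$ is strictly triangular and $B^{n+1}=0$, so that $G^{-1}=\sum_{j=0}^n(-B)^j$. We substitute this in Proposition \ref{formula} with $r=n$ and expand. We obtain a signed sum of terms, and the list of terms depends only on $n$. Each term is $s_n^{\,n}\,\mathbf 1\,\Pi\,\mathbf h(q_n)$, where $\Pi$ is a product of matrices $B(q_j^{\pm1})$ and $D(q_j^{-1})$. If the factors of the first kind are $B(y_1),\dots,B(y_m)$, in this order, then the term equals
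$$\sum_{\sigma_0<\dots<\sigma_m}\lambda(\dim\sigma_0,\dots,\dim\sigma_m)\;h(\Sigma/\sigma_m;q_n)\prod_{j=1}^m g(\sigma_j/\sigma_{j-1};y_j).$$
Here the sum runs over the chains in $\ess$, and $\lambda$ is a Laurent monomial in $s_1,\dots,s_{n+1}$ which depends only on the term and on the dimensions. We group the chains by their dimensions and expand the polynomials $g$ and $h$ into monomials. By \eqref{betti} we get
$$F^{(n)}_\Sigma=\sum_{a,k}C_{a,k}\;b^k_a(X(\Sigma)),$$
where the $C_{a,k}\in\ZZ[s_1^{\pm1},\dots,s_{n+1}^{\pm1}]$ do not depend on $\Sigma$. The left side belongs to $\ZZ[s_1,\dots,s_{n+1}]=\ZZ[x_0,\dots,x_n]$. So we may delete from each $C_{a,k}$ the monomials with a negative exponent. Comparing coefficients in $x_0,\dots,x_n$ gives the claim.

(ii) By Proposition \ref{strata} and its proof, the varieties $S(\sigma)$ are the connected components of the sets $S_e$. By Proposition \ref{invariance}, the map $\varphi$ sends each $S(\sigma)$ onto some $S(\sigma')$ of the same dimension. Taking closures gives $\varphi(V(\sigma))=V(\sigma')$, hence the isomorphism of posets. The entries of $G(q)$ record the stalks of $IC_{V(\sigma)}$ along $S(\rho)$, so this isomorphism preserves $G(q)$ as well as $D(q)$. The second part of Proposition \ref{formula} gives $F^{(r)}_\sigma=F^{(r)}_{\sigma'}$ for all $r$. The assertion on $\Sigma/\sigma$ follows from (i) and Proposition \ref{invariance}, applied to $V(\sigma)$ and $V(\sigma')$.

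(iii) Both cones have the same dimension $n$. Let $\Sigma$ be the fan of faces of $\tau$ and let $x\in U_\tau$ be the fixed point. By \eqref{rec} we have
$$h(\Sigma/\sigma;q)=q^{\codim\sigma}g(\tau/\sigma;q^{-1}).$$
By Proposition \ref{strata} and Theorem \ref{toricih}, the right side of \eqref{betti} is then the dimension of the stalk of $\HH^{2e(a)-k}K_a$ at $x$. These dimensions are topological invariants of the germ by Proposition \ref{invariance}. The expansion in (i) used only the right side of \eqref{betti}, so it expresses $F^{(n)}_\tau$ in terms of them.
\end{proof}

\begin{example}
Let $\Sigma$ be complete of dimension $4$, and write $f_j$ for the number of its $j$-dimensional cones. The flag vector is determined by the $f_j$ and by $f_{\{1,3\}}$. Besides intersection cohomology, three of the new Betti numbers suffice:
$$b=b^0_{(4;2,1)},\qquad b'=b^0_{(4;2,0)},\qquad b''=b^0_{(4;2,1;0,0)}.$$
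Indeed, $b$ and $b'$ are the sums of $g_1$ over the essential cones of dimension $3$ and $4$ respectively, and $b''$ is the sum of $g_1(\sigma)$ over the incident pairs $\sigma<\rho$ of such cones. Hence $f_{\{1,3\}}=3f_3+b$, and Proposition \ref{formula} with $r=1$ gives
$$\sum_{j=0}^4f_j\,(q-1)^{4-j}=h(\Sigma;q)-b\,(q+q^2)-(b'-b'')\,q.$$
For the face fan of the $4$-cube we have
$$h(\Sigma;q)=1+12q+14q^2+12q^3+q^4,\qquad (b,b',b'')=(24,32,48).$$
The right side is $1+4q-10q^2+12q^3+q^4$. We recover $(f_1,f_2,f_3,f_4)=(16,32,24,8)$ and $f_{\{1,3\}}=96$.
\end{example}

\end{document}
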